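\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\HHom}{\mathcal{H}om}
\newcommand{\EExt}{\mathcal{E}xt}
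\newcommand{\EEnd}{\mathcal{E}nd}
\newcommand{\dR}{\mathbf{R}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rg}{rg}

\begin{document}
\title[Derived autoequivalences of orbifold surfaces]{Derived autoequivalences of log del Pezzo stacks\\ and other orbifold surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper gives explicit generators for the group of derived autoequivalences of every complex orbifold surface with ample or anti-ample canonical class, and in particular of the canonical stack of every log del Pezzo surface. The group is a semidirect product of the standard autoequivalences with one group of twists for each stacky point. These local groups are quotients of affine Artin groups, and are affine braid groups when the stabilizer is abelian. On an arbitrary orbifold surface the same twists account for all non-standard autoequivalences which preserve supports; this answers over $\C$ a question of Ito and Olander. The proof shortens complexes on the minimal resolution of a Du Val singularity by an induction over its partial resolutions, and applies to all finite subgroups of $\GL(2,\C)$, including those containing reflections.
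\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An \emph{orbifold surface} is a smooth, connected, separated Deligne--Mumford stack $\sX$ of dimension two, with trivial generic stabilizer and projective coarse moduli space $X$. The canonical stack of a log del Pezzo surface is a basic example. The derived category $D(\sX)$ always carries the group of \emph{standard} autoequivalences
\[ \Z\times\big(\Pic\sX\rtimes\Aut\sX\big), \]
generated by the shift, line bundles and automorphisms. If $\sX$ is a variety and $K_\sX$ or $-K_\sX$ is ample, there are no others \cite{BO01}. For stacks this fails, because of autoequivalences concentrated at single points. Ito and Olander \cite{IO26} ask for a description of these on surfaces.

Let $G_x\subset\GL(2,\C)$ be the stabilizer of a closed point $x$, and set $H_x=G_x\cap\SL(2,\C)$. The set $\Sigma$ of points with $H_x\neq 1$ is finite. For $x\in\Sigma$, every $G_x$-orbit $o$ of irreducible representations of $H_x$ defines a twist functor $\tau_{x,o}$ of $D(\sX)$, which is the identity away from $x$ (see Section \ref{ssec:twists}). Let $B_x$ be the group generated by these finitely many functors. Our main theorem says that nothing else is needed.

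\begin{thm}[{= (\ref{thm:global})}]\label{thm:main}
Let $\sX$ be an orbifold surface such that $K_\sX$ or $-K_\sX$ is ample. Then
\[ \Aut D(\sX)=\Big(\prod_{x\in\Sigma}B_x\Big)\rtimes\Big(\Z\times(\Pic\sX\rtimes\Aut\sX)\Big). \]
\end{thm}

The group $B_x$ depends only on the subgroup $G_x\subset\GL(2,\C)$. It lies between the Artin group and the Coxeter group obtained by folding the McKay graph of $H_x$ along the action of $G_x$. At a cyclic point $\frac1n(1,a)$ it is the affine braid group of type $\widetilde A_{m-1}$, where $m=\gcd(n,a+1)$ (Proposition \ref{prop:Bx}).

Without any assumption on the canonical class, we obtain the following. Say that $\Phi$ \emph{preserves supports} if $\Supp\Phi(E)=\Supp E$ for all $E$.

\begin{thm}[{= (\ref{thm:local})}]\label{thm:main2}
On any orbifold surface $\sX$, the group of autoequivalences which preserve supports is $\big(\prod_{x\in\Sigma}B_x\big)\rtimes(\Z\times\Pic\sX)$.
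\end{thm}

Both theorems are deduced from a statement about complexes on the minimal resolution $Y$ of a Du Val singularity. Let $\sP$ be the McKay tilting bundle, and let $\Gamma$ be any finite group of automorphisms of the singularity.

\begin{thm}[{special case of (\ref{thm:shorten})}]\label{thm:main3}
Let $E\in D(Y)$ be a $\Gamma$-invariant complex which is a vector bundle away from the exceptional curves. Suppose that $\Ext^i(E,E)=0$ for $i>0$. Then a product of twists along $\Gamma$-orbits of simple objects, and their inverses, takes $E$ to a direct sum of summands of $\sP$.
\end{thm}

The proof has two ingredients:
\begin{enumerate}[(i)]
\item the extreme terms of $E$ define a torsion pair, and tilting towards it either shortens $E$, or shortens $E$ at the generic point of some exceptional curve;
\item in the second case we contract the remaining curves. A weak form of the vanishing of $\Ext^{>0}$ survives at the new, smaller singularities, and we use induction.
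\end{enumerate}

\subsection{Related works and further problems}

Kawamata \cite{Kaw04} extended the theorem of Bondal and Orlov to canonical stacks whose canonical divisor generates every local class group. Ito and Olander \cite{IO26} treat tame stacks with trivial generic stabilizer. They exclude local autoequivalences under an analogous pointwise generation hypothesis on $\omega_\sX$, and study the example $\mathbb P(1,1,n)$. For complex surfaces, generation by $\omega_\sX$ amounts to $\Sigma=\varnothing$.

If $G_x\subset\SL(2,\C)$, the McKay correspondence \cite{KV00} turns the local problem into one on a configuration of $(-2)$-curves. In type $A$ it was solved by Ishii and Uehara \cite{IU05}, and the relations were determined in \cite{IUU10}. Their argument uses the classification of pure sheaves on a chain of curves, which has no counterpart in types $D$ and $E$. No classification of sheaves is needed here.

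The idea of shortening a complex by twisting at its extreme cohomology is borrowed from work on categories of finite Dynkin type, by Bapat, Deopurkar and Licata \cite{BDL23} and by Hara and Wemyss \cite{HW22}. In affine type this process need not stop. That infinite sequences of tilts approach geometric hearts is known from the study of torsion classes by Baumann, Kamnitzer and Tingley \cite{BKT14} and by Shimpi \cite{Shi25}. Proposition \ref{prop:dichotomy} is an equivariant statement of this kind, for which we give a direct proof. Ingredient (ii) is what allows us to continue past the limit.

When $G_x$ is not abelian, we do not prove that the braid relations are the only relations in $B_x$, although we expect this. We also leave aside tame stacks in positive characteristic.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} fixes the setting and constructs the groups $B_x$. Section \ref{sec:tilts} studies invariant torsion pairs. Section \ref{sec:shorten} contains the proof of Theorem \ref{thm:main3}. In Section \ref{sec:aut} we prove Theorems \ref{thm:main} and \ref{thm:main2} and give examples.

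\subsection*{Notation and conventions}
The ground field is $\C$, and $D(-)$ is the bounded derived category of coherent sheaves or finitely generated modules. Autoequivalences of $D(\sX)$ are of Fourier--Mukai type and are taken up to isomorphism of kernels. For canonical stacks every exact $\C$-linear autoequivalence is of this type \cite{Kaw04}. A \emph{heart} is the heart of a bounded t-structure; a heart contained in another is equal to it. Angle brackets denote extension closure.
\begin{center}
\begin{tabular}{cl}
Notation & Meaning\\\hline
$\pi\colon\sX\to X$ & orbifold surface and its coarse space\\
$Y\to\Spec R$ & minimal resolution of a complete Du Val singularity\\
$U$ & complement of the exceptional fibre in $Y$\\
$D_c$ & objects of $D(Y)$ supported on the exceptional fibre\\
$\sA$; $S_0,\dots,S_r$ & perverse heart of $D_c$; its simple objects
\end{tabular}
\end{center}

\section{Preliminaries}\label{sec:prelim}

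We collect facts on orbifold surfaces in \ref{ssec:orb} and on the McKay correspondence in \ref{ssec:mckay}. The twists at a stacky point are defined in \ref{ssec:twists}.

\subsection{Orbifold surfaces}\label{ssec:orb}
For a finite subgroup $G\subset\GL(2,\C)$ write $\Lambda_G=\C[[s,t]]\rtimes G$. Coherent sheaves on the completion of $\sX$ at $x$ are the finitely generated $\Lambda_{G_x}$-modules. We write $E_x$ for the completion of $E\in D(\sX)$.

The stabilizers act faithfully on the tangent spaces. Hence a suitable sum $\sV$ of tensor powers of the tangent bundle contains every irreducible representation of $G_x$ in its fibre at $x$, for all $x$. We fix such a $\sV$. The functor $\pi_*\HHom(\sV,-)$ identifies $\Coh\sX$ with the coherent modules over $\sE=\pi_*\EEnd(\sV)$, and the completion of $\sE$ at $x$ is Morita equivalent to $\Lambda_{G_x}$. Kernels correspond to complexes of $\sE$-bimodules on $X\times X$.

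The Serre functor of $D(\sX)$ is $-\otimes\omega_\sX[2]$, so every autoequivalence commutes with $-\otimes\omega_\sX$. The characters of $G_x/H_x$ are the powers of the determinant. Therefore, for a coherent sheaf $M$,
\begin{equation}\label{eq:invariants}
\pi_*(M\otimes\omega_\sX^j)=0\ \text{ for all }j\quad\Longrightarrow\quad (M_x)^{H_x}=0\ \text{ for all }x.
\end{equation}

\subsection{The McKay correspondence}\label{ssec:mckay}
Let $H\subset\SL(2,\C)$ be finite and nontrivial, let $R=\C[[s,t]]^H$, and let $Y\to\Spec R$ be the minimal resolution. Denote by $C_1,\dots,C_r$ the exceptional curves and by $F$ the fundamental cycle. There is a tilting bundle $\sP=\sO_Y\oplus\sP'$ giving an equivalence $D(Y)\simeq D(\Lambda_H)$, compatible with the normalizer of $H$ in $\GL(2,\C)$ \cite{KV00,VdB04}. We use it without further comment.

The bundle $\sP^\vee$ is \emph{full}: it is globally generated and its dual has no $H^1$. Every full bundle is a sum of summands of $\sP^\vee$ \cite{AV85,Esn85}. Modules of finite length correspond to the heart
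\[ \sA=\{Q\in D_c\mid \Hom^k(\sP,Q)=0\text{ for }k\neq0\}, \]
whose simple objects are
\[ S_0=\sO_F(F)[1],\qquad S_j=\sO_{C_j}(-1)\quad(1\le j\le r); \]
see \cite[\S3.5]{VdB04} or \cite[Theorem 3.1]{GR22}. So objects of $\sA$ have cohomology sheaves in degrees $-1$ and $0$. The heart $\sA$ contains $\sO_y$ for each closed point $y$, and $\sO_{C_j}(-k)[1]$ for $k\gg0$. The Grothendieck group $K(D_c)$ is the affine root lattice, with simple roots $[S_j]$ and null root $\delta=[\sO_y]$. A sheaf of generic length $m_j$ along $C_j$ has class in $\sum_{j\geq 1} m_j[S_j]+\Z\delta$.

Each $S_j$ is spherical and defines an autoequivalence
\[ T_j(E)=\Cone\big(\dR\Hom(S_j,E)\otimes S_j\to E\big) \]
of $D(Y)$, which acts on $K(D_c)$ as a simple reflection. The $T_j$ satisfy the braid relations \cite{ST01}. On modules, $T_j=\dR\Hom(I_j,-)$, where $I_j\subset\Lambda_H$ is the annihilator of $S_j$. Along a reduced word, the derived tensor product of the $I_j$ is their product as ideals, and it depends only on the element of the affine Weyl group $W$ \cite{IR08,BIRS09}.

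Now let $\Gamma$ be a finite group acting on $R$. It acts on $Y$, preserves $\sP$ up to multiplicities of summands, fixes $S_0$, and permutes $S_1,\dots,S_r$ by automorphisms of the Dynkin diagram. We choose the multiplicities to be the ranks, so that $\sP$ is invariant. Here an object is \emph{invariant} if it is isomorphic to all its translates. In a $\Gamma$-orbit $o\subset\{0,\dots,r\}$, either no two vertices are adjacent, or $o=\{j,l\}$ is a simple edge. Set
\[ \tau_o=\prod_{j\in o}T_j\qquad\text{or}\qquad\tau_o=T_jT_lT_j \]
accordingly. These functors commute with $\Gamma$. We denote by $B(\Gamma)$ the group they generate. Their images in $W$ are Coxeter generators of the fixed subgroup $W^\Gamma$, and reduced words in them are reduced in $W$ \cite[Appendix]{Lus03}. Hence there are surjections
\begin{equation}\label{eq:artin}
\mathrm{Artin}(W^\Gamma)\twoheadrightarrow B(\Gamma)\twoheadrightarrow W^\Gamma.
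\end{equation}

For the purposes of induction we also allow $H=1$. Then $r=0$, $Y=\Spec R$, the heart $\sA$ consists of the modules of finite length, and $B(\Gamma)$ is trivial by definition.

\subsection{Twists at a stacky point}\label{ssec:twists}
Let $x\in\Sigma$, and write $G=G_x$, $H=H_x$, $\Gamma=G/H$. For an orbit $o$ we have $\tau_o=\dR\Hom(I_o,-)$, where $I_o$ is the corresponding product of ideals. It is $G$-stable, so $I_o\Lambda_G=I_o\otimes_{\Lambda_H}\Lambda_G$ is a two-sided ideal of finite colength in $\Lambda_G$. It determines an ideal sheaf $\mathcal J\subset\sE$, equal to $\sE$ away from $x$.

\begin{definition}
We set $\tau_{x,o}=\dR\HHom_\sE(\mathcal J,-)$, and let $B_x$ be the group generated by the $\tau_{x,o}$ as $o$ varies.
\end{definition}

After completing at $x$ and restricting to $\Lambda_H$, the functor $\tau_{x,o}$ and its left adjoint become $\tau_o$ and $\tau_o^{-1}$. So the unit and counit are isomorphisms, and $\tau_{x,o}$ is indeed an autoequivalence. If $o$ contains no edge, then
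\[ \tau_{x,o}(E)=\Cone\Big(\bigoplus_\rho\dR\Hom(\sO_x\otimes\rho,E)\otimes(\sO_x\otimes\rho)\to E\Big), \]
where $\rho$ runs over the irreducible representations of $G$ lying over $o$.

\begin{proposition}\label{prop:Bx}
The assignment $\tau_{x,o}\mapsto\tau_o$ is an isomorphism $B_x\simeq B(\Gamma)$. If $G$ is abelian and $H$ has order $m$, then $B_x$ is the Artin group of type $\widetilde A_{m-1}$.
\end{proposition}

\begin{proof}
A word in the $\tau_{x,o}$, or in the $\tau_o$, is given by an invertible complex of bimodules which agrees with the diagonal bimodule away from one point. If the word preserves modules of finite length, this complex is a bimodule which is locally projective on one side. It is then reflexive, hence isomorphic to the diagonal. Every simple $\Lambda_H$-module is a summand of the restriction of a simple $\Lambda_G$-module. So in either group a word is trivial exactly when it maps $\sA$ into $\sA$. This proves the first claim.

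If $G$ is abelian, all orbits are single vertices. The second claim is then the faithfulness of the action of the affine braid group of type $A$ on $D_c$, proved in \cite{IUU10}.
\end{proof}

\section{Invariant tilts of the perverse heart}\label{sec:tilts}

In this section and the next, $R$ and $\Gamma$ are as in \ref{ssec:mckay}. In this section $r\geq1$.

\begin{definition}
A heart in $D_c$ is \emph{reachable} if it equals $\beta\sA$ for some $\beta\in B(\Gamma)$.
\end{definition}

\begin{lemma}\label{lem:normal}
Let $\Psi$ be a covariant or contravariant autoequivalence of $D_c$ which commutes with $\Gamma$ on objects. If $\Psi\sA$ is reachable, then $\Psi$ permutes the reachable hearts.
\end{lemma}

\begin{proof}
Composing with an element of $B(\Gamma)$, we may assume $\Psi\sA=\sA$. Then $\Psi$ permutes the $S_j$ and their orbits. Conjugation by $\Psi$ takes the twist along $S$ to the twist along $\Psi S$, or to its inverse in the contravariant case. So $\Psi$ normalizes the action of $B(\Gamma)$ on hearts.
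\end{proof}

A heart $\sK$ is a \emph{tilt} of a heart $\sB$ if $\sB\subset\langle\sK,\sK[-1]\rangle$. Equivalently, $\sK=\langle\sF[1],\sT\rangle$ for a torsion pair $(\sT,\sF)$ in $\sB$, namely $\sT=\sB\cap\sK$ and $\sF=\sB\cap\sK[-1]$. Every simple object of $\sB$ lies in $\sT$ or in $\sF$.

\begin{lemma}\label{lem:move}
Let $\sK$ be a $\Gamma$-invariant tilt of $\beta\sA$, with torsion pair $(\sT,\sF)$. Suppose that $\beta S_j\in\sT$, and let $o$ be the orbit of $j$. Then $\sK$ is a tilt of $\beta\tau_o\sA$, with torsion-free class $\langle\sF,\ \beta S_l[-1]\mid l\in o\rangle$.
\end{lemma}

\begin{proof}
We may assume $\beta=1$. We have $T_jS_j=S_j[-1]$, and for $l\neq j$ the object $T_jS_l$ is the universal extension of copies of $S_j$ by $S_l$. Hence
\[ T_j\sA=\langle S_j^\perp,S_j[-1]\rangle,\qquad S_j^\perp=\{Q\in\sA\mid\Hom(S_j,Q)=0\}. \]
Since $S_j\in\sK$, this lies in $\langle\sK,\sK[-1]\rangle$. It is generated under extensions by $\sT\cap S_j^\perp$ and $\langle\sF,S_j[-1]\rangle$, so these two classes form its torsion pair.

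By invariance $S_l\in\sT$ for all $l\in o$. If $o$ contains no edge, then $T_jS_l=S_l$ for $l\in o\setminus\{j\}$, and we repeat the step for each vertex. If $o=\{j,l\}$ is an edge, we repeat it at $T_jS_l$, which is an extension of $S_j$ by $S_l$, and then at $T_jT_lS_j=S_l$. Both objects lie in $\sK$.
\end{proof}

We call the passage from $\beta\sA$ to $\beta\tau_o\sA$ in Lemma \ref{lem:move} a \emph{move}.

\begin{proposition}\label{prop:dichotomy}
Let $\sK$ be a $\Gamma$-invariant tilt of $\sA$, with torsion pair $(\sT,\sF)$. Suppose that $\sK[-1]$ is not reachable. Then there exist $\beta\in B(\Gamma)$ and an exceptional curve $C$ such that $\beta^{-1}\sK$ is a tilt of $\sA$ and contains $\sO_C(-k)[1]$ for all $k\gg0$. If $S_1,\dots,S_r\in\sF$, one can take $\beta=1$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} we find a nonzero $\Gamma$-invariant linear form $\xi\colon K(D_c)\to\mathbb R$ with $\xi(\delta)=0$ and $\xi\geq0$ on $\sF$.

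Let $\sB$ be a reachable heart of which $\sK$ is a tilt. Its torsion class is nonzero, since $\sB\neq\sK[-1]$. So it contains a simple object, and a move is possible. We obtain an infinite sequence of moves $\sA=\sB_0,\sB_1,\dots$, with increasing torsion-free classes.

Let $\lambda_n\colon K(D_c)\to\Z$ be the length function of $\sB_n$. It is $\Gamma$-invariant and nonnegative on $\sF\subset\sB_n$. Also $\lambda_n(\delta)$ is independent of $n$, because $W$ fixes $\delta$. If $S$ is a simple object at which we move $\sB_n$, then $\lambda_n(S)=1$, while $S[-1]\in\sB_{n'}$ gives $\lambda_{n'}(S)<0$ for $n'>n$. So the $\lambda_n$ are pairwise distinct integral forms, and $\|\lambda_n\|\to\infty$. Take for $\xi$ a limit point of $\lambda_n/\|\lambda_n\|$.

\textbf{Step 2:} we reduce to the case $\xi(S_j)\geq0$ for $1\le j\le r$.

Start again from $\beta=1$. Suppose that $\sK$ is a tilt of $\beta\sA$, that $\xi\geq0$ on its torsion-free class, and that $\xi(\beta S_j)<0$ for some $j\geq1$. Then $\beta S_j$ is not torsion-free, so we can move at its orbit. By Lemma \ref{lem:move}, $\xi\geq0$ on the new torsion-free class. The move lowers the number of positive roots $\alpha$ of the finite root system with $\xi(\beta\alpha)<0$. So the process stops, and we replace $\sK$ and $\xi$ by $\beta^{-1}\sK$ and $\xi\circ\beta$. If $S_1,\dots,S_r\in\sF$, no move is made.

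\textbf{Step 3:} we conclude.

The classes $\delta,[S_1],\dots,[S_r]$ form a basis of $K(D_c)$, so $\xi(S_j)>0$ for some $j\geq1$. Let $C=C_j$, and let $k$ be such that $\sO_C(-k)[1]\in\sA$. Consider a nonzero quotient $Q$ of this object in $\sA$. The cohomology sequence gives $\sH^0(Q)=0$, so $Q=M[1]$ for a sheaf $M$. It has no zero-dimensional subsheaf, as $\Hom(\sO_y,Q[-1])=0$. Hence the nonzero map $\sO_C(-k)\to M$ is injective, and $\xi(Q)\leq-\xi(S_j)<0$. Thus $\sO_C(-k)[1]$ has no nonzero quotient in $\sF$, and it lies in $\sT\subset\sK$.
\end{proof}

\section{Shortening complexes on the minimal resolution}\label{sec:shorten}

For $E\in D(Y)$, a heart $\sB\subset D_c$, and a set $V$ of points of the scheme $Y$, define the \emph{ranges}
\begin{align*}
\rg_\sB(E)&=\{k\mid\Hom^k(E,Q)\neq0\text{ for some }Q\in\sB\},\\
\rg_V(E)&=\{k\mid H^k(E^\vee\otimes^{\mathbf L}\kappa(p))\neq0\text{ for some }p\in V\}.
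\end{align*}
Thus $k\in\rg_\sA(E)$ if and only if the minimal complex of projective $\Lambda_H$-modules representing $E$ is nonzero in degree $-k$. Similarly, $\rg_Y(E)\subset[u,v]$ means that $E^\vee$ is locally a complex of vector bundles in degrees $u,\dots,v$. By semicontinuity $\rg_Y$ is computed at closed points, so
\[ \rg_U(E)\subset\rg_Y(E)\subset\rg_\sA(E). \]
We consider the condition
\begin{equation}\tag{$*$}\label{eq:star}
\text{for all $i>0$, the $R$-module $\Ext^i(E,E)$ has no nonzero submodule of finite length.}
\end{equation}
It says that a class in $\Ext^{i}(E,E)$ which vanishes on every affine open subset of $U$ is zero. Both \eqref{eq:star} and $\rg_U(E)$ are unchanged by line bundles, and by twists along spherical objects of $D_c$.

\begin{thm}\label{thm:shorten}
Let $E\in D(Y)$ be $\Gamma$-invariant and satisfy \eqref{eq:star}. Let $I$ be an interval containing $\rg_U(E)$. Then $\rg_\sB(E)\subset I$ for some reachable heart $\sB$. Equivalently, $\rg_\sA(\beta E)\subset I$ for some $\beta\in B(\Gamma)$.
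\end{thm}

Theorem \ref{thm:main3} follows by taking $I=\{0\}$.

\subsection{The torsion pair of a complex}

\begin{lemma}\label{lem:pair}
Let $E\neq0$ be invariant and satisfy \eqref{eq:star}. Let $u$ and $v$ be the least and greatest elements of $\rg_\sA(E)$, and suppose that one of them is not in $\rg_U(E)$. Then $u<v$, the class
\[ \sF=\{Q\in\sA\mid\Hom^u(E,Q)=0\} \]
is a $\Gamma$-invariant torsion-free class, and the corresponding tilt $\sK$ has $\rg_\sK(E)\subset[u,v-1]$.
\end{lemma}

\begin{proof}
If $u=v$, then $E$ is a shift of a nonzero vector bundle and $u\in\rg_U(E)$. So $u<v$. At each point of $U$, the minimal free complex representing $E$ has length less than $v-u$. Hence $\Ext^{v-u}(E,E)$ has finite length, and it vanishes by \eqref{eq:star}.

Represent $E$ by projective modules in degrees $-v,\dots,-u$, and let $A=H^{-u}(E)$. On modules we have $\Hom^u(E,-)=\Hom(A,-)$, while $\Hom^v(E,-)$ is right exact and $\Hom^{>v}(E,-)=0$. The first fact shows that $\sF$ is a torsion-free class, whose torsion class $\sT$ consists of the iterated extensions of finite length quotients of $A$. The others give
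\[ \Hom^v(E,A)=\Ext^{v-u}(E,E)=0, \]
and then $\Hom^v(E,\sT)=0$. So $\Hom^*(E,Q)$ lies in degrees $[u,v-1]$ both for $Q\in\sT$ and for $Q\in\sF[1]$.
\end{proof}

\subsection{From the surface back to a reachable heart}
In this subsection $r\geq1$.

\begin{lemma}\label{lem:return}
Let $E$ be invariant and satisfy \eqref{eq:star}. If $\rg_Y(E)\subset[u,v]$, then $\rg_\sB(E)\subset[u,v]$ for some reachable heart $\sB$.
\end{lemma}

\begin{proof}
Fix an invariant ample line bundle $L$ on $Y$. We first prove the statement for $E_N=E\otimes L^{-N}$ and all $N\gg0$.

By Serre vanishing, $\dR\Hom(E_N,\sP)$ has no cohomology in degrees above $v$. This complex is the dual of the minimal complex of $E_N$, so $\rg_\sA(E_N)$ is bounded above by $v$. Moreover $\Hom^k(E_N,M)=0$ for every sheaf $M$ and $k<u$. Applying this to $S_0[-1],S_1,\dots,S_r$ gives $\rg_\sA(E_N)\subset[u-1,v]$.

If $u-1\notin\rg_\sA(E_N)$, take $\sB=\sA$. Otherwise Lemma \ref{lem:pair} applies, since $u-1\notin\rg_U(E_N)$. It gives a tilt $\sK$ with $\rg_{\sK[-1]}(E_N)\subset[u,v]$ and torsion-free class
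\[ \sF=\{Q\in\sA\mid\Hom^{u-1}(E_N,Q)=0\}. \]
This class contains the sheaves $S_1,\dots,S_r$. For an exceptional curve $C$, the derived restriction $E_N^\vee|_C$ is locally a complex of vector bundles starting in degree $u$. So its cohomology sheaf $\sH^u$ is torsion-free, and
\[ \Hom^{u-1}(E_N,\sO_C(-k)[1])=H^0\big(C,\sH^u(E_N^\vee|_C)(-k)\big)=0\qquad\text{for }k\gg0. \]
Thus $\sO_C(-k)[1]$ lies in $\sF$, and not in $\sK$. By the last assertion of Proposition \ref{prop:dichotomy}, $\sK[-1]$ is reachable, and we take $\sB=\sK[-1]$.

Now apply this to $\sP$, with $u=v=0$. For $N\gg0$ we find a reachable heart contained in $\sA\otimes L^{-N}$, hence equal to it. By Lemma \ref{lem:normal}, tensoring with $L^{-N}$ permutes the reachable hearts. So the statement for $E_N$ implies the statement for $E$.
\end{proof}

\begin{corollary}\label{cor:bundles}
\begin{enumerate}[(i)]
\item Let $\Psi$ be an autoequivalence of $D(Y)$ which preserves $D_c$ and commutes with $\Gamma$. If $\Psi\sP$ is a vector bundle, then $\Psi$ permutes the reachable hearts.
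\item The duality $\DD=(-)^\vee[2]$ permutes the reachable hearts.
\end{enumerate}
\end{corollary}

\begin{proof}
By Serre duality, $\DD\sA$ consists of the objects $Q\in D_c$ with $\Hom^k(\sP^\vee,Q)=0$ for $k\neq0$. The bundles $\Psi\sP$ and $\sP^\vee$ are invariant and have no higher self-extensions. Lemma \ref{lem:return} shows that $\Psi\sA$ and $\DD\sA$ contain reachable hearts, so they are reachable. Conclude by Lemma \ref{lem:normal}.
\end{proof}

\subsection{Localization on a partial resolution}
Let $g\colon Y\to Z$ be the contraction of a $\Gamma$-invariant proper subset of the exceptional curves. For a closed point $z\in Z$, set $Y_z=Y\times_Z\Spec\widehat\sO_{Z,z}$. This is the minimal resolution of a Du Val or regular point, with fewer than $r$ exceptional curves. The stabilizer $\Gamma_z$ acts on it, so we have a group $B(\Gamma_z)$ acting on $D(Y_z)$.

\begin{lemma}\label{lem:localize}
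\begin{enumerate}[(i)]
\item If $E$ satisfies \eqref{eq:star}, then so does $E|_{Y_z}$.
\item Choose one point $z$ in each $\Gamma$-orbit of singular points of $Z$, and elements $\beta_z\in B(\Gamma_z)$. There is a product $\Psi$ of twists along spherical objects of $D_c$, and of their inverses, which commutes with $\Gamma$, permutes the reachable hearts, and satisfies $(\Psi E)|_{Y_z}\simeq\beta_z(E|_{Y_z})$ for all $E$. It is the identity over the regular locus of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\mathcal R^i=R^ig_*(E^\vee\otimes^{\mathbf L} E)$. By flat base change, $\Ext^i(E|_{Y_z},E|_{Y_z})$ is the completed stalk of $\mathcal R^i$ at $z$. If it has a nonzero submodule of finite length, then $\mathcal R^i$ has a nonzero global section supported at $z$. The fibres of $Z\to\Spec R$ have dimension at most one, so there is an exact sequence
\[ 0\to H^1(Z,\mathcal R^{i-1})\to\Ext^i(E,E)\to H^0(Z,\mathcal R^i)\to0, \]
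whose first term has finite length. A lift of the section therefore generates a nonzero submodule of finite length in $\Ext^i(E,E)$. For $i>0$ this contradicts \eqref{eq:star}.

(ii) The simple objects on $Y_z$ are $\sO_{F_z}(F_z)[1]$, where $F_z$ is the fundamental cycle over $z$, and the $S_j$ with $g(C_j)=z$. They are spherical on $Y$. The twists along them commute with restriction to $Y_z$ and are the identity away from $g^{-1}(z)$. So it suffices to treat one point $z$ and one generator $\beta_z$ of $B(\Gamma_z)$.

If $\beta_z$ belongs to a $\Gamma_z$-orbit of curves, take $\Psi=\tau_o$, where $o$ is the $\Gamma$-orbit containing it. Otherwise, take the product $\Psi$ of the commuting twists along $\sO_{F_{z'}}(F_{z'})$, for $z'\in\Gamma z$. By Corollary \ref{cor:bundles} we only have to check that $\Psi\sP$ is locally free on $Y_z$.

The sheaf $R^1g_*\sP$ has finite support and its sections are a quotient of $H^1(Y,\sP)=0$, so it vanishes. Hence $\sP^\vee|_{Y_z}$ is full, and $\sP|_{Y_z}$ is a sum of summands of the tilting bundle of $Y_z$. The nontrivial indecomposable summands are orthogonal to $\sO_{F_z}(F_z)$, so the twist fixes them. It takes $\sO$ to the nonsplit extension of $\sO_{F_z}(F_z)$ by $\sO$, which is $\sO(F_z)$.
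\end{proof}

\subsection{Proof of Theorem \ref{thm:shorten}}
We may assume $E\neq0$, and we argue by induction on $r$. Among the reachable hearts, choose one on which the range of $E$ has least diameter. Replacing $E$ by a translate under $B(\Gamma)$, we may assume that this heart is $\sA$. Let $u$ and $v$ be the extreme elements of $\rg_\sA(E)$. It suffices to show that both lie in $\rg_U(E)$. Suppose that they do not.

If $r=0$, the only tilts of $\sA$ are $\sA$ and $\sA[1]$, and Lemma \ref{lem:pair} gives a contradiction. So let $r\geq1$.

\textbf{Step 1:} we reduce to the case $v\notin\rg_U(E)$.

The dual $E^\vee$ is invariant and satisfies \eqref{eq:star}. We have $\rg_{\DD\sB}(E^\vee)=-\rg_\sB(E)$ and $\rg_U(E^\vee)=-\rg_U(E)$. By Corollary \ref{cor:bundles} (ii), we may therefore replace $E$ by a translate of $E^\vee$ if necessary. From now on $\rg_U(E)\subset[u,v-1]$.

\textbf{Step 2:} we remove $v$ from the range at the generic point of a curve.

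Let $\sK$ be the tilt of Lemma \ref{lem:pair}, so that $\rg_\sK(E)\subset[u,v-1]$. By minimality, $\sK[-1]$ is not reachable. Take $\beta$ and $C$ from Proposition \ref{prop:dichotomy}, and replace $(E,\sK)$ by $(\beta^{-1}E,\beta^{-1}\sK)$. We still have $\sA\subset\langle\sK,\sK[-1]\rangle$, and hence
\[ \rg_Y(E)\subset\rg_\sA(E)\subset[u,v]. \]
For $k\gg0$ we have $\sO_C(-k)[1]\in\sK$. Therefore
\[ 0=\Hom^{v}(E,\sO_C(-k)[1])=H^1\big(C,\sH^v(E^\vee|_C)(-k)\big), \]
which forces $\sH^v(E^\vee|_C)$ to be a torsion sheaf. So the range of $E$ at the generic point of $C$ lies in $[u,v-1]$. By invariance, the same holds for every curve in the orbit $\Gamma C$.

\textbf{Step 3:} we remove $v$ from the range on $Y$.

Let $g\colon Y\to Z$ contract the exceptional curves which are not in $\Gamma C$, and let $z\in Z$ be a closed point. A point of $Y_z$ outside its exceptional fibre maps to $U$ or to the generic point of a curve in $\Gamma C$. So the range of $E|_{Y_z}$ at such points lies in $[u,v-1]$. By Lemma \ref{lem:localize} (i) and the induction hypothesis, there is $\beta_z\in B(\Gamma_z)$ with
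\[ \rg_{Y_z}\big(\beta_z(E|_{Y_z})\big)\subset[u,v-1]. \]
At regular points $\beta_z=1$. Let $\Psi$ be as in Lemma \ref{lem:localize} (ii). Then $\Psi E$ is invariant and satisfies \eqref{eq:star}, and $\rg_Y(\Psi E)\subset[u,v-1]$.

By Lemma \ref{lem:return}, $\rg_\sB(\Psi E)\subset[u,v-1]$ for a reachable heart $\sB$. The heart $\Psi^{-1}\sB$ is reachable, and the range of $E$ on it lies in $[u,v-1]$. This contradicts minimality. \qed

\section{The autoequivalence group of \texorpdfstring{$\sX$}{X}}\label{sec:aut}

We characterize the standard autoequivalences in \ref{ssec:standard}, prove the main theorems in \ref{ssec:proofs}, and list examples in \ref{ssec:examples}.

\subsection{Standard autoequivalences}\label{ssec:standard}

\begin{lemma}\label{lem:standard}
Let $\Phi$ be an autoequivalence of $D(\sX)$ which restricts to an autoequivalence of the category of sheaves of finite length. Then $\Phi$ is the composition of an automorphism of $\sX$ and the tensor product with a line bundle.
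\end{lemma}

\begin{proof}
The derived fibre of the kernel $K$ over a point $\iota\colon\Spec\C\to\sX$ is $\Phi(\iota_*\C)$, a sheaf of finite length. So $K$ is a sheaf, flat over the first factor and with support finite over it; see \cite[Lemma 3.31]{Huy06}, applied on \'etale charts. In particular, $K$ is Cohen--Macaulay of pure dimension two. The kernel of $\Phi^{-1}$ is a twist and shift of $K^\vee$, so $\Supp K$ is also finite over the second factor. Hence each component of $\Supp K$ dominates both factors.

At a general point, $\iota_*\C$ is simple, and its image is a simple sheaf at a point with trivial stabilizer. So the image of $\Supp K$ in $X\times X$ is finite and birational over both factors. As $X$ is normal, it is the graph of an automorphism $f$.

The functor $\Phi$ matches the simple sheaves at $x$ with those at $f(x)$. Hence $f$ preserves the order of the cyclic stabilizer along each curve. An orbifold is recovered functorially from its coarse space and these orders, by forming canonical stacks and root stacks \cite[Theorem 1]{GS17}. So $f$ lifts to $\sX$, and we may assume $f=\mathrm{id}$.

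Now $K$ corresponds to an invertible $\sE$-bimodule $M$. The two actions of $\sO_X$ on $M$ agree generically, hence everywhere since $K$ is pure, and $M$ is reflexive. Generically $\sE$ is a matrix algebra, so $M$ is isomorphic to a fractional two-sided ideal. At the generic point of a prime divisor $\mathcal D\subset\sX$, the lattices in the simple generic module form a single chain $\sO(j\mathcal D)$, $j\in\Z$, and every projective module is a sum of these. Multiplication by $M$ is an order-preserving bijection of the chain, so it is a translation by an integer $j_{\mathcal D}$. Thus $M$ agrees in codimension one with the bimodule of $\sO(\sum j_{\mathcal D}\mathcal D)$. Both are reflexive, so they are equal.
\end{proof}

\subsection{Proof of the main theorems}\label{ssec:proofs}
Let $B\subset\Aut D(\sX)$ be the group generated by all the $B_x$.

\begin{lemma}\label{lem:semidirect}
We have $B=\prod_{x\in\Sigma}B_x$. The standard autoequivalences normalize $B$ and meet it trivially.
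\end{lemma}

\begin{proof}
Standard autoequivalences permute the ideals $\mathcal J$ of \ref{ssec:twists}, and twists at distinct points commute. An element of $B$ is the identity away from finitely many points. A standard autoequivalence with this property is trivial, since a line bundle on $\sX$ is determined in codimension one. Finally, suppose $\prod\beta_x=1$ with $\beta_x\in B_x$. Then each $\beta_x$ preserves sheaves of finite length, so it is trivial by the proof of Proposition \ref{prop:Bx}.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $\Phi\in\Aut D(\sX)$ and $E=\Phi(\sV)$. Assume that
\begin{enumerate}[(a)]
\item $\Phi$ and $\Phi^{-1}$ preserve the class of objects with finite support;
\item $\pi_*(\EExt^i(E,E)\otimes\omega_\sX^j)=0$ for all $i>0$ and all $j$.
\end{enumerate}
Then $\beta\Phi$ is standard for some $\beta\in B$.
\end{proposition}

\begin{proof}
By (b) and \eqref{eq:invariants}, $\Ext^i_{\Lambda_{H_x}}(E_x,E_x)=0$ for all $i>0$ and all $x$.

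A minimal complex of free modules of length $\ell>0$ over a commutative local ring has a nonzero self-extension of degree $\ell$. So $E_x$ is a shift of a free module for $x\notin\Sigma$. By (a), $E$ does not have finite support. Since $\sX\setminus\Sigma$ is connected, after a shift $E$ is a vector bundle there.

For $x\in\Sigma$, the complex $E_x\in D(\Lambda_{H_x})$ is invariant under $\Gamma=G_x/H_x$, because it comes from $D(\Lambda_{G_x})$. It satisfies \eqref{eq:star} and $\rg_U(E_x)=\{0\}$. By Theorem \ref{thm:shorten} and Proposition \ref{prop:Bx}, there is $\beta_x\in B_x$ such that $(\beta_xE)_x$ is projective over $\Lambda_{H_x}$, that is, free over $\C[[s,t]]$. So $\Phi'=(\prod\beta_x)\Phi$ takes $\sV$ to a vector bundle.

Let $Q$ be a sheaf of finite length. Then $\Phi'^{-1}Q$ has finite support, and
\[ \Hom^k(\sV,\Phi'^{-1}Q)=\Hom^k(\Phi'\sV,Q)=0\qquad\text{for }k\neq0. \]
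By the choice of $\sV$, the object $\Phi'^{-1}Q$ is a sheaf. Sheaves of finite length form a heart in the category of objects with finite support. So $\Phi'^{-1}$ maps this heart onto itself, and Lemma \ref{lem:standard} applies.
\end{proof}

\begin{thm}\label{thm:global}
If $K_\sX$ or $-K_\sX$ is ample, then $\Aut D(\sX)=B\rtimes\big(\Z\times(\Pic\sX\rtimes\Aut\sX)\big)$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:semidirect}, it is enough to verify (a) and (b) for every $\Phi$. Some nonzero power $L$ of $\omega_\sX$ is the pull-back of an ample line bundle $L_0$ on $X$, and $\Phi$ commutes with $-\otimes L$.

An object $Q$ has finite support if and only if $Q\otimes L\simeq Q$. Indeed, $L_0$ is trivial near any finite set. Conversely, such an isomorphism makes the Hilbert polynomials of the sheaves $\pi_*\HHom(\sV,\sH^i(Q))$ constant. This gives (a).

For (b) we use Serre vanishing, as in \cite[proof of Proposition 1.5]{HS26}. For fixed $j$ and $k\gg0$,
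\begin{align*}
H^0\big(X,\pi_*(\EExt^i(E,E)\otimes\omega_\sX^j)\otimes L_0^k\big)
&=\Hom^i(E,E\otimes\omega_\sX^j\otimes L^k)\\
&=\Hom^i(\sV,\sV\otimes\omega_\sX^j\otimes L^k).
\end{align*}
The last group vanishes for $i>0$, and (b) follows.
\end{proof}

\begin{thm}\label{thm:local}
For any orbifold surface $\sX$, the autoequivalences which preserve supports form the group $B\rtimes(\Z\times\Pic\sX)$.
\end{thm}

\begin{proof}
The generators of this group are $\sO_X$-linear equivalences, so they preserve supports. Conversely, suppose that $\Phi$ preserves supports. Then (a) holds.

Let $V\subset X$ be an affine open subset. The category $D(\pi^{-1}V)$ is the quotient of $D(\sX)$ by the objects supported outside $\pi^{-1}V$, so $\Phi$ induces an autoequivalence of it. Hence
\[ \Ext^i_{\pi^{-1}V}(E,E\otimes\omega_\sX^j)=\Ext^i_{\pi^{-1}V}(\sV,\sV\otimes\omega_\sX^j)=0\qquad\text{for }i>0, \]
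which is (b). So $\beta\Phi$ is standard for some $\beta\in B$. Its automorphism part fixes every point of $X$, and is therefore trivial.
\end{proof}

\subsection{Examples}\label{ssec:examples}

\begin{example}
Let $\sX$ be the canonical stack of a log del Pezzo surface with cyclic singularities $\frac{1}{n_i}(1,a_i)$. Then $B$ is the product of the Artin groups of types $\widetilde A_{m_i-1}$, over the points with $m_i=\gcd(n_i,a_i+1)>1$.

For $\mathbb P(1,1,n)$ with $n$ even, $B$ is free of rank two. For a Markov triple $(a,b,c)$, the numbers $m_i$ of the plane $\mathbb P(a^2,b^2,c^2)$ are $a$, $b$ and $c$.
\end{example}

\begin{example}
Suppose that $G_x$ is the complex reflection group $G_4$ of order $24$. Then $H_x$ is the quaternion group, and $G_x$ rotates three leaves of the diagram $\widetilde D_4$. So $B_x$ has three generators, which satisfy the braid relations of type $\widetilde G_2$.

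In general, a non-abelian stabilizer has $H_x\neq1$. By \eqref{eq:artin}, it always contributes an infinite group of non-standard autoequivalences.
\end{example}

\end{document}
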